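\documentclass[11pt]{amsart}
\usepackage{amssymb,geometry,enumitem}
\theoremstyle{plain}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\setlist[enumerate]{label=\textup{(\alph*)},leftmargin=9mm}

\def\bbC{\mathbb{C}}\def\bbF{\mathbb{F}}\def\Gm{\mathbb{G}_m}
\def\bbN{\mathbb{N}}\def\bbP{\mathbb{P}}\def\bbQ{\mathbb{Q}}
\def\frakM{\mathfrak{M}}\def\n{\mathfrak{n}}\def\fraku{\mathfrak{u}}
\def\mo{\mathbf{g}}\def\bfH{\mathbf{H}}\def\bfr{\mathbf{r}}
\def\calA{\mathcal{A}}\def\calB{\mathcal{B}}\def\calK{\mathcal{K}}
\def\calW{\mathcal{W}}\def\calY{\mathcal{Y}}
\def\E{\mathrm{E}}\def\R{\mathrm{R}}\def\M{\mathrm{M}}
\def\Td{T_{\mathrm{dil}}}\def\Ts{T_{\mathrm{sp}}}
\DeclareMathOperator{\CC}{CC}\DeclareMathOperator{\cc}{cc}
\DeclareMathOperator{\mC}{mC}\DeclareMathOperator{\Fun}{Fun}
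\DeclareMathOperator{\Lag}{Lag}\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\ind}{ind}\DeclareMathOperator{\Stab}{Stab}
\DeclareMathOperator{\eu}{eu}\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Sym}{Sym}

\title{On Hall algebras of quivers: the Maulik--Okounkov Lie algebra}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $Q$ be an arbitrary quiver. We prove that the positive half of the Maulik--Okounkov Lie algebra of $Q$ is the Hall Lie algebra of all constructible functions on the indecomposable representations of $Q$, taken modulo specialization. The same construction gives the full homology of every Nakajima quiver variety, and turns the stable envelopes into Hall products. We deduce that motivic Chern classes map the motivic Hall algebra of $Q$ onto the slope zero part of the preprojective K-theoretic Hall algebra.
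\end{abstract}

\maketitle
\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

Ringel showed that the representations of a quiver $Q$ without loops give rise to the positive half of the associated Kac--Moody algebra \cite{Rin}. Over $\bbC$ this takes the following form, see \cite{Lu}, \cite{Rie}, \cite{Jo}. The constructible functions on the indecomposable representations form a Lie algebra $\n$ for the Hall bracket, and the functions attached to the vertices generate that positive half. Outside of finite type they generate very little of $\n$. The weight space of $\n$ at an imaginary root $v$ has uncountable dimension. The Kac--Moody multiplicity of $v$ is only the constant term of the Kac polynomial $A_v(t)$, which counts absolutely indecomposable representations over finite fields \cite{Ka}, \cite{Ha}.

The Lie algebra which accounts for the whole Kac polynomial has a different origin. Maulik and Okounkov \cite{MO} used stable envelopes on Nakajima quiver varieties to attach a Yangian and a graded Lie algebra $\mo$ to any quiver. Schiffmann and Vasserot \cite{SV2} embedded the localized cohomological Hall algebra of the preprojective algebra in the positive half of this Yangian, and conjectured that the two coincide. This was proved in \cite{BD} and \cite{SV3}, along with Okounkov's conjecture that the graded root multiplicities of $\mo$ are the Kac polynomials. In these proofs the indecomposable representations of $Q$ enter only through a count of points.

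The purpose of this paper is to extend Ringel's theorem from the Kac--Moody algebra to $\mo$. We show that $\mo_+$ is the quotient of the \emph{whole} Lie algebra $\n$ by one elementary relation, the analogue of rational equivalence for constructible functions. This defines $\mo_+$ directly from the objects which Kac counted, with no doubled quiver and no $R$-matrix.

\smallskip

\emph{Hall algebras.} Let $Q$ be any finite quiver. Loops and oriented cycles are allowed. Let $\E(v)$ be the space of complex representations of dimension $v$, with its action of $G(v)=\prod_iGL(v_i)$. Let $\bfH(v)$ be the space of invariant constructible functions $\E(v)\to\bbQ$. The Hall product on $\bfH=\bigoplus_v\bfH(v)$ is
$$(f*g)(X)=\int_{Y\subseteq X}f(X/Y)\,g(Y)\,d\chi,$$
and $\n\subset\bfH$ consists of the functions supported on indecomposables. An invariant constructible function $F$ on $\E(v)\times\bbP^1$ has a \emph{specialization} $\psi_cF\in\bfH(v)$ at each $c\in\bbP^1$, given by Euler characteristics of nearby fibers. We call the functions $\psi_0F-\psi_\infty F$ \emph{null}. They form a two-sided ideal. Let $\bar\bfH$ be the quotient algebra and $\bar\n$ the image of $\n$ in it.

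\smallskip

\emph{Main results.} The Lie algebra $\mo$ is defined over $\Bbbk=H_T^*(\mathrm{pt})$. Here $T=\Ts\times\Td$, where $\Ts$ rescales the arrows of $Q$ and $\Td=\Gm$ dilates the cotangent directions with weight $\hbar$. Let $\bar\mo_+$ be the specialization of $\mo_+$ in which $\hbar=1$ and the weights of $\Ts$ are zero. One recovers $\mo_+$ from it by extension of scalars \cite{BD}.

\begin{thmA}\hfill
\begin{enumerate}
\item Characteristic cycles induce a Lie algebra isomorphism $\bar\n\simeq\bar\mo_+$.
\item The algebra $\bar\bfH$ is the enveloping algebra of $\bar\n$.
\item The space $\bar\n(v)$ has dimension $A_v(1)$. It has a natural filtration whose Poincar\'e polynomial is $A_v(t)$.
\end{enumerate}
\end{thmA}

Okounkov's conjecture is used only to deduce (c) from (a). The proof of Theorem~A rests on a similar description of the homology of quiver varieties. For $w\neq0$ let $\n(v,w)$ be the space of constructible functions on indecomposable framed representations of $Q$, and let $\bar\n(v,w)$ be its image modulo null functions. Let $\frakM(v,w)$ be the Nakajima quiver variety.

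\begin{thmB}\hfill
\begin{enumerate}
\item Characteristic cycles identify $\n(v,w)$ with the space of all $\Td$-stable Lagrangian cycles on $\frakM(v,w)$.
\item They induce an isomorphism $\bar\n(v,w)\simeq H_*^{\Td}(\frakM(v,w))/(\hbar-1)$.
\item The two stable envelopes are given by the two Hall products $h_1\otimes h_2\mapsto h_2*h_1$ and $h_1\otimes h_2\mapsto h_1*h_2$.
\end{enumerate}
\end{thmB}

See Theorem~\ref{T:B} for the precise statement. The dimension of the space in (b) is the sum of \emph{all} the Betti numbers of $\frakM(v,w)$. By (c), the Maulik--Okounkov $R$-matrix is the operator which exchanges subobject and quotient in a Hall product.

There is also a quantum version. Let $\bbF$ be the fraction field of the representation ring of $T$. Let $\calB$ be Negu\c t's slope zero subalgebra of the preprojective K-theoretic Hall algebra over $\bbF$, see \cite{N2}. By \cite{Zh}, it is the positive half of the quantum group attached to the K-theoretic stable envelopes of slope zero. The motivic Hall algebra of $Q$ is spanned by the varieties with a $G(v)\times\Ts$-equivariant map to $\E(v)$.

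\begin{thmC}
The motivic Chern class is a surjective homomorphism from the motivic Hall algebra of $Q$, with coefficients in $\bbF$, onto $\calB$.
\end{thmC}

We do not determine the kernel in Theorem C.

\smallskip

\emph{Examples.} In finite type there are no nonzero null functions, and Theorem A is the classical statement. For the Jordan quiver, $\n(v)$ is the space of constructible functions on the line of eigenvalues. A point can be moved to infinity, so only the constant function survives, in accordance with $A_v(t)=t$. For the Kronecker quiver and an imaginary root one gets the functions on $\bbP^1$. The point and the constant function survive, and $A_v(t)=t+1$. For the four subspace quiver and the minimal imaginary root, the indecomposables form a projective line with three doubled points. A general point specializes to the sum of the two points in each pair. This leaves four classes of points and the constant function, and $A_v(t)=t+4$.

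\smallskip

\emph{Earlier work.} The closest result is due to Hennecart \cite{He}. He proved that characteristic cycles are compatible with Hall products, and used them to compare Lusztig's sheaves with the top degree part of the seminilpotent cohomological Hall algebra. For a quiver without loops this concerns the Kac--Moody subalgebra. To reach the rest of $\mo_+$ we allow all constructible functions, and take $\Td$-equivariant classes of Lagrangians which are not nilpotent. Over a finite field the whole Hall algebra is a quantum Borcherds algebra \cite{SvdB}, and its numerical relation with $\mo$ is discussed in \cite{BS}, \cite{Sc}.

Theorem B(a) is a version for cycles of the link between indecomposables and quiver varieties found in \cite{CV}. For cotangent bundles of flag varieties, stable envelopes were related to characteristic classes of Schubert cells in \cite{RV}, \cite{AMSS}. In \cite{BD} they are related to the product of a framed cohomological Hall algebra, and the idea of studying a root vector through its bracket with a framing vertex also occurs there. Rim\'anyi \cite{Rim} studied motivic Chern classes in shuffle algebras for Dynkin quivers. The degree bounds on these classes are due to Feh\'er, Rim\'anyi and Weber \cite{FRW}. Lemma~\ref{L:window} adapts the window arguments of \cite{HL}, \cite{AO}.

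\smallskip

\emph{Plan of the paper.} Section 2 collects the facts on characteristic cycles and quiver varieties that we need. Section 3 introduces the two Lie algebras. In Section 4 we first deduce Theorem A from Theorem B, and then prove the three parts of Theorem B. Section 5 contains the proof of Theorem C.

\section{Reminder on characteristic cycles and quiver varieties}

\subsection{Constructible functions}

All varieties are over $\bbC$. Functions, cycles, Chow groups and Borel--Moore homology groups $H_*$ have rational coefficients. Let $\Fun(X)$ be the space of constructible functions on a smooth variety $X$. A \emph{family} is an element $F$ of $\Fun(X\times\bbP^1)$, and we write $F_t=F(\cdot,t)$. Its specialization at $c$ is
$$\psi_cF(x)=\int_{B_\epsilon(x)}F_t\,d\chi,\qquad 0<|t-c|\ll\epsilon\ll1,$$
where $B_\epsilon(x)$ is a closed ball. It is constructible and independent of the choice of coordinates. Specialization commutes with smooth pullback, with proper pushforward, and with the external product by a fixed function \cite{Ve}.

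A function is \emph{null} if it has the form $\psi_0F-\psi_\infty F$. Any two points of $\bbP^1$ may replace $0$ and $\infty$. When we consider functions invariant under a gauge group, we require $F$ to be invariant too.

\begin{lemma}\label{L:fun}\hfill
\begin{enumerate}
\item Let a torus $A$ act linearly on a vector space $E$. For $A$-invariant families, specialization commutes with restriction to $E^A$.
\item The quotient of $\Fun(X)$ by the null functions has dimension at most $\dim CH_*(X)$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (a) we may assume that $A=\Gm$. Choose balls which are stable under the unit circle. A semialgebraic set on which the circle acts without fixed points does not contribute to an Euler integral.

For (b), filter the quotient by the dimension of the support. The $k$-th graded piece is a quotient of the group of $k$-cycles. Let $Y\subset X\times\bbP^1$ be a subvariety of dimension $k+1$ which dominates $\bbP^1$. The function $\psi_c1_Y$ is supported on the fiber $Y_c$, and its generic value on a component of $Y_c$ is the multiplicity of that component. So the $k$-th graded piece is a quotient of $CH_k(X)$.
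\end{proof}

\subsection{Characteristic cycles}\label{S:CC}

\subsubsection{}
Let $M$ be a smooth symplectic variety on which $\Td$ acts with $t^*\omega=t\omega$. Let $\Lag(M)$ be the space of $\Td$-stable Lagrangian cycles. A \emph{Lagrangian family} is a cycle $\Lambda$ on $M\times\bbP^1$ whose components are $\Td$-stable, dominate $\bbP^1$ and have Lagrangian general fiber. Let $\Lambda_c$ be its fiber at $c$, viewed as a cycle.

We use the following standard facts. See \cite[ch.~IX]{KS} for the first two and \cite[\S4]{Sa} for the third.

\begin{itemize}[leftmargin=12mm]
\item[(C1)] There is an isomorphism $\CC:\Fun(X)\to\Lag(T^*X)$, compatible with external products, such that $\CC(1_Y)=(-1)^{\dim Y}[T^*_YX]$ if $Y$ is smooth, connected and closed.
\item[(C2)] Let $p:Y\to X$ be a map of smooth varieties. If $p$ is smooth of relative dimension $d$, then $\CC(p^*f)$ is $(-1)^d$ times the inverse image of $\CC(f)$ in $Y\times_XT^*X\subset T^*Y$. If $p$ is proper, then $\CC(p_*f)$ is obtained from $\CC(f)$ by refined pullback and pushforward along $T^*Y\leftarrow Y\times_XT^*X\to T^*X$.
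\item[(C3)] For each family $F$ there is a Lagrangian family $\Lambda$ with $\Lambda_c=\CC(\psi_cF)$ for all $c$. Every Lagrangian family in $T^*X$ arises in this way, and $F$ can be chosen invariant if $\Lambda$ is.
\end{itemize}

In (C3), an irreducible $\Lambda$ is the relative conormal variety of its image in $X\times\bbP^1$, and $F$ is the Euler obstruction of that image up to a sign. The identities in (C2) hold in the top homology of a closed isotropic subset. Hence they also hold in equivariant homology.

\subsubsection{}\label{S:res}
Let a connected linear algebraic group $H$ act linearly on a vector space $E$. By equivariant resolution of singularities and induction on the dimension, the invariant functions are spanned by the functions $p_*1_Y$, where $Y$ is a smooth connected $H$-variety and $p:Y\to E$ is projective and equivariant.

Let $Z_p\subset Y\times E^*$ be the zero locus of the section $(y,\xi)\mapsto dp_y^*(\xi)$ of $T^*Y\otimes\hbar$. The map $p\times1$ sends it onto a closed isotropic subset of $T^*E$, on which the moment map of $H$ vanishes. By (C2) we have
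\begin{equation}\label{E:vir}
\CC(p_*1_Y)=(-1)^{\dim Y}(p\times1)_*[Z_p]^{vir},
\end{equation}
where $[Z_p]^{vir}$ is the localized Euler class of the section.

Now assume that $H=L\times A$ with $A=\Gm$, and write $H_A^*(\mathrm{pt})=\bbQ[\varpi]$. Let $E=E^A\oplus N$, let $\eu_A(N)$ be the product of the $A$-weights of $N$, and let $\iota:T^*E^A\to T^*E$ be the inclusion.

\begin{lemma}\label{L:loc}
Let $f\in\Fun(E)$ be $H$-invariant. For any large enough invariant closed isotropic subset $\Lambda\subset T^*E$, we have in $H_*^{L\times\Td}(\Lambda^A)[\varpi]$
$$\iota^![\CC(f)]=\eu_A(N)\,[\CC(f|_{E^A})]+\text{terms of degree less than $\dim N$ in }\varpi.$$
\end{lemma}

\begin{proof}
We may assume that $f=p_*1_Y$. Let $p^A:Y^A\to E^A$ be the restriction of $p$, and let $N_Y$ be the normal bundle of $Y^A$ in $Y$. The localization formula \cite{GP} expresses $[Z_p]^{vir}$ as the pushforward of
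$$\frac{\eu(N_Y^*\otimes\hbar)}{\eu(N_Y)\,\eu(N^*\otimes\hbar)}\cap[Z_{p^A}]^{vir}.$$
The map $\iota^!\iota_*$ is the product by $\eu(N)\eu(N^*\otimes\hbar)$. Further, $\eu(N_Y^*\otimes\hbar)/\eu(N_Y)$ equals $(-1)^{\operatorname{rk}N_Y}+O(\varpi^{-1})$. So, by \eqref{E:vir}, the leading term is $\eu_A(N)[\CC(p^A_*1_{Y^A})]$. Finally $p^A_*1_{Y^A}=f|_{E^A}$, because a variety and its fixed locus have the same Euler characteristic.
\end{proof}

\subsection{Quiver varieties}

\subsubsection{}
Let $Q=(I,\Omega)$. For $v,w\in\bbN^I$ fix $I$-graded spaces $V$, $W$ of these dimensions, and set
$$\E(v,w)=\E(v)\oplus\Hom_I(W,V),\qquad\R(v,w)=T^*\E(v,w).$$
We write their points as $(x,a)$ and $(x,a,x^*,a^*)$. The torus $\Ts=\Gm^\Omega$ rescales the components of $x$ and acts symplectically on $\R(v,w)$. The torus $\Td$ rescales $(x^*,a^*)$. Let $\M(v,w)$ be the zero fiber of the moment map of $G(v)$, and put $\M(v)=\M(v,0)$.

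An \emph{unframed subrepresentation} of a point of $\R(v,w)$ is a graded subspace of $\ker a^*$ which is stable under $x$ and $x^*$. The point is \emph{stable} if it has no nonzero unframed subrepresentation. The stable locus $\M_s(v,w)$ is smooth, and $G(v)$ acts freely on it. The quotient $\frakM(v,w)$ is symplectic and is projective over the affine quotient $\frakM_0(v,w)$. Let $d_{v,w}$ be its dimension.

\begin{lemma}\label{L:chow}
Set $\frakM=\frakM(v,w)$. The cycle class map from Chow groups to homology is bijective for $\frakM^T$, for $\frakM^{\Td}$ and for $\frakM$.
\end{lemma}

\begin{proof}
This is Nakajima's argument \cite[\S7.3]{Na}, which applies equally to quivers with loops. The torus $T$ contracts $\frakM_0(v,w)$ to a point, so $\frakM^T$ is projective. On $\frakM\times\frakM$ there is an equivariant vector bundle, the cohomology of a three-term complex of tautological bundles, with an invariant section whose zero scheme is the diagonal. Its restriction to the diagonal is the tangent bundle. Taking the $T$-invariant part, we see that the diagonal of each component of $\frakM^T$ is rationally equivalent to a sum of external products. This implies the claim for $\frakM^T$, see \cite{ES}. The other two varieties are filtered by affine bundles over the components of $\frakM^T$, by the Bia{\l}ynicki-Birula decomposition for a generic contracting cocharacter.
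\end{proof}

In particular the homology of $\frakM$ is even, and its equivariant homology for any torus is a free module.

\subsubsection{}\label{S:strata}
Assume that $w\neq0$. For $\gamma\leqslant v$, let $U_\gamma\subset\M(v,w)$ be the open set where the largest unframed subrepresentation has dimension $\leqslant\gamma$. Let $S_\gamma\subset U_\gamma$ be the closed subset where this dimension is $\gamma$. Thus $S_0=\M_s(v,w)$.

Fix a decomposition $V=V_1\oplus V_2$ with $\dim V_1=\gamma$. Let $\rho$ be the cocharacter which rescales $V_1$. Let $P$ be the stabilizer of $V_1$, with Levi factor $L$, and put $\fraku=\Hom_I(V_2,V_1)$. We have $\R(v,w)=\R^-\oplus\R^\rho\oplus\R^+$, where $\rho$ has weight $\pm1$ on $\R^\pm$, and
$$\dim\R^\pm=n:=\dim\E(v,w)-\dim\E(v,w)^\rho.$$
Let $\iota$ be the inclusion of $\R^\rho$, and set $Z_\gamma=U_\gamma\cap\R^\rho=\M(\gamma)\times\M_s(v-\gamma,w)$.

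\begin{lemma}\label{L:strata}\hfill
\begin{enumerate}
\item We have $S_\gamma=G(v)\times_P\calY$, where $\calY$ is a vector bundle of rank $n-\dim\fraku$ over $Z_\gamma$.
\item Let $c$ be an $L$-equivariant cycle or K-theory class on $Z_\gamma$. Let $\ind(c)$ be the class on $S_\gamma$ induced from its pullback to $\calY$. Then $\iota^!\ind(c)$ is the product of $c$ by the Euler class of a vector bundle of rank $n$ on which $\rho$ has weights $\pm1$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\calY$ be the set of points whose largest unframed subrepresentation is $V_1$. Its fiber over $(z_1,z_2)\in Z_\gamma$ is the kernel of the linear map $\R^+\to\fraku$ given by the moment map. The transpose of this map is the infinitesimal action $\Hom_I(V_1,V_2)\to\R^-$. Its kernel consists of the morphisms $z_1\to z_2$, and it is zero because $z_2$ is stable. Hence $\calY$ is a vector bundle of the stated rank. The proper injective map $G(v)\times_P\calY\to U_\gamma$ is unramified for the same reason. This proves (a).

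Over the open cell of $G(v)/P$, the space $S_\gamma$ is a vector bundle of rank $n$ over $Z_\gamma$. Since $\iota$ has codimension $2n$, part (b) is the excess intersection formula.
\end{proof}

\section{Definition of $\bar\n$ and $\mo$}

\subsection{The Hall algebra}

\subsubsection{}
Let $h$ be an invariant function on $\E(v_1)\times\dots\times\E(v_r)$. Define $\Ind(h)(X)$ to be the Euler integral of $h(X_1,X_2/X_1,\dots,X/X_{r-1})$ over the filtrations of $X$ with subquotients of dimensions $v_1,\dots,v_r$. Then $f_2*f_1=\Ind(f_1\boxtimes f_2)$. The map $\Ind$ is a smooth pullback followed by a proper pushforward, so it commutes with specialization. Hence the null functions form an ideal of $\bfH$.

Let $f_1,\dots,f_r\in\n$ and let $X_1,\dots,X_m$ be nonzero representations. The torus $\Gm^m$ acts on the filtrations of $\bigoplus_kX_k$. Computing the Euler integral on the fixed points gives Riedtmann's formula \cite{Rie}
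\begin{equation}\label{E:Rie}
(f_1*\dots*f_r)(X_1\oplus\dots\oplus X_m)=
\begin{cases}0&\text{if }m>r,\\
\sum_{\sigma\in\mathfrak S_r}\prod_kf_{\sigma(k)}(X_k)&\text{if }m=r.\end{cases}
\end{equation}
In particular $\n$ is a Lie subalgebra of $\bfH$.

\begin{lemma}\label{L:split}
Let $f\in\bfH(v)$. Assume that each $X$ with $f(X)\neq0$ satisfies $\dim\End X=m$ and is a direct sum of representations of dimensions $v_1,\dots,v_r$. Then there is an invariant function $h$ on $\prod_k\E(v_k)$, vanishing wherever $f(X_1\oplus\dots\oplus X_r)$ does, such that $f-\Ind(h)$ is supported on $\{\dim\End<m\}$. The same holds for families.
\end{lemma}

\begin{proof}
Let $c(X)$ be the Euler characteristic of the set of split filtrations of $X$ of type $(v_1,\dots,v_r)$. Consider the torus which rescales the indecomposable summands of $X$. Its fixed points show that $c(X)$ is the number of ways to distribute these summands into $r$ groups of the given dimensions. So $c(X)>0$ if $f(X)\neq0$. Put $h(X_1,\dots,X_r)=(f/c)(\bigoplus_kX_k)$. The split filtrations contribute $f$ to $\Ind(h)$. For any other filtration we have $\dim\End X<\dim\End(\gr X)$.
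\end{proof}

\subsubsection{}
Let $w\neq0$. Let $\tilde Q$ be the quiver with one more vertex $\infty$ and $w_i$ arrows from $\infty$ to $i$. A point of $\E(v,w)$ is a representation of $\tilde Q$ of dimension $v+\delta_\infty$. Let $\bfH(v,w)$, $\n(v,w)$ and $\bar\n(v,w)$ be the corresponding spaces for $\tilde Q$. So $\bfH(v,w)$ consists of the $G(v)$-invariant functions on $\E(v,w)$. A point $(x,a)$ is indecomposable if no proper direct summand of $x$ contains $a(W)$. Let $e_w$ be the function $1$ on the point $\E(0,w)$.

Given a decomposition $W=W_1\oplus W_2$, we can instead use one new vertex for each nonzero $W_k$. The Hall product of that quiver gives a map
$$\bfH(v_2,w_2)\otimes\bfH(v_1,w_1)\to\bfH(v_1+v_2,w),$$
where we integrate over the subrepresentations $V_1\oplus W_1$. By (C2), every point in the support of $\CC(f_2*f_1)$ preserves such a subspace $V_1\oplus W_1$. The same holds for $\Ind(h)$ in place of $f_2*f_1$.

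\begin{lemma}\label{L:inv}
Let $w$ be arbitrary and let $S\subset G(w)\times\Ts$ be a torus. Every class in $\bar\n(v,w)$ is represented by an $S$-invariant element of $\n(v,w)$.
\end{lemma}

\begin{proof}
Any decomposable point is fixed by a cocharacter of $G(v)$ all of whose fixed points are decomposable. So Lemma~\ref{L:fun}(a) gives
\begin{equation}\label{E:psin}
F_t\in\n(v,w)\ \text{for all }t\ \Longrightarrow\ \psi_cF\in\n(v,w).
\end{equation}
Let $f\in\n(v,w)$ and let $s$ be a cocharacter of $S$. Put $F(z,t)=f(s(t)z)$ for $t\in\Gm$, and extend it by zero. Then $\psi_1F=f$. Since $F(s(u)z,t)=F(z,ut)$, the function $\psi_0F$ is invariant under $s$. It is also invariant under any subgroup of $S$ which preserves $f$. Now repeat this for a basis of cocharacters.
\end{proof}

\subsubsection{}\label{S:jpi}
Fix a vertex $i$ with $v_i\neq0$, and write $e=e_{\delta_i}$. Define $j:\bfH(v)\to\bfH(v,\delta_i)$ and $\pi:\bfH(v,\delta_i)\to\bfH(v)$ by
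$$j(f)=[e,f]=f(x)\,1_{a\neq0},\qquad\pi(h)(x)=\int_{[a]\in\bbP(V_i)}h(x,a)\,d\chi.$$
Both maps commute with specialization, and $\pi j=v_i$. The map $j$ sends $\n(v)$ into $\n(v,\delta_i)$. The map $\pi$ sends $\n(v,\delta_i)$ into $\n(v)$. Indeed, if $V=V'\oplus V''$ is a nontrivial decomposition of $x$, then the integral localizes to $\bbP(V_i')\sqcup\bbP(V_i'')$, where $h$ vanishes. Therefore
\begin{equation}\label{E:jinj}
j:\bar\n(v)\to\bar\n(v,\delta_i)\ \text{is injective.}
\end{equation}

\subsection{Stable envelopes}

Let $A_w$ be the diagonal torus of $G(w)$, and set
$$F_w=\bigoplus_vF_w(v),\qquad F_w(v)=H_*^{A_w\times T}(\frakM(v,w)).$$
The scalars in $A_w$ act trivially. Let $F_w^\circ\subset F_w$ be the equivariant homology for the quotient by the scalars, and put $F_i=F_{\delta_i}^\circ$. Let $|w\rangle$ be the class of the point $\frakM(0,w)$.

Let $w=w_1+w_2$, and let $A=\Gm$ rescale $W_1$. The fixed locus of $A$ in $\frakM(v,w)$ is the disjoint union of the varieties $X=\frakM(v_1,w_1)\times\frakM(v_2,w_2)$. For such an $X$, let $\tilde A\subset G(v)\times A$ be the subgroup which rescales $V_1\oplus W_1$. Let $N$ and $N'$ be the moving parts of $\E(v,w)$ and of the Lie algebra of $G(v)$ under $\tilde A$. We use the polarization attached to the orientation,
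$$\varepsilon_X=\eu_{\tilde A}(N)/\eu_{\tilde A}(N')=\pm\varpi^{\operatorname{codim}X/2}.$$

Let $\mathfrak L_\pm$ be the closed set of points $z$ such that $t^{\pm1}z$ has a limit as $t\to0$ in $A$. The stable envelopes $\Stab_\pm:F_{w_1}\otimes_\Bbbk F_{w_2}\to F_w$ are linear over the equivariant parameters. They are characterized as follows \cite[thm.~3.3.4]{MO}. If $y$ is a class on $X$ which does not involve $\varpi$, then $\Stab_\pm(y)$ is supported on $\mathfrak L_\pm$, and for each $X'$ we have
\begin{equation}\label{E:stab}
\Stab_\pm(y)|_{X'}=\delta_{X,X'}\,\varepsilon_X\,y+\text{terms of degree less than $\tfrac12\operatorname{codim}X'$ in }\varpi.
\end{equation}
These conditions determine the class. Indeed, the difference of two solutions restricts, on the fixed component of a maximal attracting cell in its support, to a multiple of the Euler class of the repelling directions. The degree bound forces this multiple to vanish, so the cell can be removed from the support. All of this is compatible with replacing $\Ts$ by a subtorus.

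\subsection{Definition of $\mo$}

The classical $R$-matrix $\bfr_{w_1,w_2}$ is defined by
$$\Stab_-^{-1}\Stab_+=1+\hbar\,\bfr_{w_1,w_2}\,\varpi^{-1}+O(\varpi^{-2}).$$
The Lie algebra $\mo$ is the $\Bbbk$-span of the matrix coefficients of $\bfr_{w,\delta_i}$ in the factor $F_i$. They are viewed as families of operators on all the spaces $F_w$. Let $\mo(v)$ be the part which raises the dimension vector by $v$, and put $\mo_+=\bigoplus_{v>0}\mo(v)$.

Let $\xi$ be a family of operators on the $F_w$, linear over the equivariant parameters and preserving $F_w^\circ$. We call it \emph{primitive} if
$$\xi\circ\Stab_\pm=\Stab_\pm\circ(\xi\otimes1+1\otimes\xi).$$
We use two facts from \cite[ch.~4,~5]{MO}.
\begin{itemize}[leftmargin=8mm]
\item The elements of $\mo$ are primitive.
\item The diagonal block of $\bfr_{w,\delta_i}$ on $F_w(u)\otimes|\delta_i\rangle$ is the scalar $\pm u_i$, with a sign which is independent of $u$ and $w$.
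\end{itemize}
The following consequence is implicit in \cite[\S5.3]{MO}.

\begin{lemma}\label{L:prim}
Let $v\in\bbN^I$ with $v_i\neq0$. Every primitive family of weight $v$ belongs to $\mo(v)$. The map $\mo(v)\to F_i(v)$, $\xi\mapsto\xi|\delta_i\rangle$, is a split injection of graded $\Bbbk$-modules.
\end{lemma}

\begin{proof}
If $\xi$ is primitive, then $\xi\otimes1+1\otimes\xi$ commutes with $\bfr_{w,\delta_i}$. Apply this identity to $y\otimes|\delta_i\rangle$, and take the coefficient of $|\delta_i\rangle$ in the second factor. We get
$$v_i\,\xi(y)=\mp(1\otimes\langle\delta_i|)\,\bfr_{w,\delta_i}\big(y\otimes\xi|\delta_i\rangle\big).$$
So $\xi$ is a matrix coefficient of $\bfr$. The same formula gives a left inverse $F_i(v)\to\mo(v)$.
\end{proof}

\section{Comparison of $\bar\n$ and $\bar\mo_+$}

\subsection{The main theorem}

\subsubsection{}
Let $w\neq0$ and $h\in\bfH(v,w)$. The cycle $\CC(h)$ lies in $\M(v,w)$. Its restriction to the stable locus descends to a cycle
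$$C(h)\in\Lag(\frakM(v,w)).$$
If $h$ is invariant under a torus $S\subset A_w\times\Ts$, let $\cc(h)$ be the class of $C(h)$ in $H_*^{S\times\Td}(\frakM(v,w))$. A function induced from a nonzero unframed subrepresentation has an unstable characteristic cycle, so it is killed by $C$. Put
$$\bar F_w(v)=H_*^{\Td}(\frakM(v,w))/(\hbar-1).$$

\begin{theorem}\label{T:B}\hfill
\begin{enumerate}
\item The map $C:\n(v,w)\to\Lag(\frakM(v,w))$ is bijective.
\item The map $\cc$ induces isomorphisms $\bar\n(v,w)\simeq H^{\Td}_{d_{v,w}}(\frakM(v,w))\simeq\bar F_w(v)$.
\item Let $S\subset\Ts$ be a torus. For $k=1,2$ let $w_k\neq0$, and let $h_k\in\n(v_k,w_k)$ be invariant under $A_{w_k}\times S$. In $A_w\times S\times\Td$-equivariant homology we have
\begin{align*}
\Stab_+(\cc(h_1)\otimes\cc(h_2))&=\cc(h_2*h_1),\\
\Stab_-(\cc(h_1)\otimes\cc(h_2))&=\cc(h_1*h_2).
\end{align*}
\end{enumerate}
\end{theorem}

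The proof occupies \S\S\ref{S:a}--\ref{S:c}. We first deduce Theorem A from it. We will apply Theorem~\ref{T:B} to several quivers, including disconnected ones.

\subsubsection{The operators $\xi_f$}
By Theorem~\ref{T:B}(b) and Lemma~\ref{L:inv}, the space $\bar F_w(v)$ is spanned by classes of $A_w\times\Ts$-invariant functions. It is a fiber of the free module $F_w^\circ(v)$. Therefore
\begin{equation}\label{E:span}
\text{the classes $\cc(h)$ of invariant $h\in\n(v,w)$ generate a submodule of full rank of $F_w^\circ(v)$.}
\end{equation}

Let $f\in\n(v)$ be $\Ts$-invariant. The pullback and pushforward in (C2) which compute $\CC(f*h)$ from $\CC(h)$ are defined on all of $H_*^{G(u)\times A_w\times T}(\M(u,w))$. They descend to the stable loci, because a subrepresentation $V_1\oplus W$ of a stable point is stable. So there is an operator $\xi_f$ on $F_w$, linear over the equivariant parameters, such that for all invariant $h\in\bfH(u,w)$
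\begin{equation}\label{E:xi}
\xi_f\cc(h)=\cc(f*h)=\cc([f,h]).
\end{equation}
The second equality holds because $C(h*f)=0$. Up to signs, $\xi_f$ is the action of the element $[\CC(f)]$ of the cohomological Hall algebra, see \cite{SV1}, \cite{He}.

By \eqref{E:span} and \eqref{E:xi}, the operator $\xi_f$ preserves $F_w^\circ$, and $\xi_{[f,g]}=[\xi_f,\xi_g]$. Next, we have
$$[f,h_2*h_1]=[f,h_2]*h_1+h_2*[f,h_1],$$
and $[f,h_k]$ is supported on indecomposables if $h_k$ is. So Theorem~\ref{T:B}(c) and \eqref{E:span} imply that $\xi_f$ is primitive. By Lemma~\ref{L:prim} we get $\xi_f\in\mo(v)$.

\subsubsection{Proof of Theorem \textup{A(a), (c)}}
Fix $v\neq0$ and $i$ with $v_i\neq0$. By Lemma~\ref{L:prim}, evaluation on $|\delta_i\rangle$ embeds $\bar\mo(v)$ in $\bar F_{\delta_i}(v)$. By \eqref{E:jinj} and Theorem~\ref{T:B}(b), the map $-\cc\circ j$ embeds $\bar\n(v)$ in the same space. For a $\Ts$-invariant $f$ we have
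$$\xi_f|\delta_i\rangle=\cc([f,e])=-\cc(jf).$$
Every class has an invariant representative. Hence $f\mapsto\xi_f$ induces a well defined injective Lie algebra homomorphism $\bar\n\to\bar\mo_+$.

Let us prove that it is onto. Let $\xi\in\mo(v)$ be homogeneous. Forget the action of $\Ts$ and invert $\hbar$. By Theorem~\ref{T:B}(b) we have $\xi|\delta_i\rangle=\hbar^k\cc(h)$ for some integer $k$ and some $h\in\n(v,\delta_i)$. We must show that the class of $h$ lies in $j(\bar\n(v))$.

Since $\xi$ is primitive, both $\Stab_+$ and $\Stab_-$ send $\xi|\delta_i\rangle\otimes|\delta_i\rangle+|\delta_i\rangle\otimes\xi|\delta_i\rangle$ to $\xi|2\delta_i\rangle$. Let $h_1,e_1$ and $h_2,e_2$ be the copies of $h,e$ for the two framing lines $W_1$ and $W_2$. By Theorem~\ref{T:B}(c), the function
$$g=[e_2,h_1]-[e_1,h_2],\qquad g(x,a_1,a_2)=h(x,a_1)\,1_{a_2\neq0}-h(x,a_2)\,1_{a_1\neq0},$$
satisfies $\cc(g)=0$ in $H_*^{B\times\Td}(\frakM(v,2\delta_i))$, where $B=GL(W_2)$.

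We now treat $B$ as part of the gauge group. Let $Q'$ be the quiver $Q$ with a new vertex $i'$ and an arrow $i'\to i$. Put $v'=v+\delta_{i'}$. Being a difference of brackets of functions supported on indecomposables, $g$ belongs to the space $\n(v',\delta_i)$ of $Q'$. The moment map of $B$ is the function $\nu=a_2^*a_2$ on $\frakM(v,2\delta_i)$, which has weight $\hbar$. The quiver variety $\frakM'=\frakM(v',\delta_i)$ of $Q'$ is the quotient by $B$ of an open subset of $\nu^{-1}(0)$.

The cycle $C(g)$ lies in $\nu^{-1}(0)$. Pushforward from $\nu^{-1}(0)$ followed by the Gysin map of $\nu$ is the product by $\hbar$. So the class of $C(g)$ in $H_*^{B\times\Td}(\nu^{-1}(0))$ is killed by $\hbar$. Hence its restriction to the free module $H_*^{\Td}(\frakM')$ is zero. By Theorem~\ref{T:B}(b) for $Q'$, the function $g$ is null for the group $G(v)\times B$. We may therefore integrate it over $[a_2]\in\bbP(V_i)$, and we find that
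$$v_i\,h-j\pi(h)$$
is null. Since $\pi(h)\in\n(v)$, this proves (a).

For (c), filter $\bar\n(v)$ by the divisibility of $\cc(jf)$ by powers of $\hbar$. By (a) and Lemma~\ref{L:prim}, the dimension of the $k$-th graded piece is the number of generators of the free module $\mo(v)$ in cohomological degree $-2k$. By \cite[thm.~A]{BD}, this number is the coefficient of $t^k$ in $A_v(t)$.\qed

\subsubsection{Proof of Theorem \textup{A(b)}}
Fix nonzero dimension vectors $v_1,\dots,v_r$, and a vertex $i_k$ in the support of each $v_k$. Let $\bar\n(v_1,\dots,v_r)$ be the space of invariant functions on $\prod_k\E(v_k)$ supported on tuples of indecomposables, modulo the null ones. We claim that the external product gives an isomorphism
\begin{equation}\label{E:kun}
\bar\n(v_1)\otimes\dots\otimes\bar\n(v_r)\simeq\bar\n(v_1,\dots,v_r).
\end{equation}

Consider the disjoint union of $r$ copies of $Q$, with dimension vector $v=(v_k)$ and framing $w=(\delta_{i_k})$. A framed representation is indecomposable if and only if its $r$ components are. The quiver variety is $\prod_k\frakM(v_k,\delta_{i_k})$. So Theorem~\ref{T:B}(b) and the K\"unneth formula give an isomorphism $\bigotimes_k\bar\n(v_k,\delta_{i_k})\simeq\bar\n(v,w)$. The maps $j$ and $\pi$, applied in each factor, exhibit \eqref{E:kun} as a retract of this isomorphism. This proves the claim.

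Now partition $\E(v)$ by the value of $\dim\End$ and by the dimensions of the indecomposable summands. By Lemma~\ref{L:split} and induction, $\bfH$ is spanned by the functions $\Ind(h)$ with $h$ supported on tuples of indecomposables. By \eqref{E:kun}, the map $U(\bar\n)\to\bar\bfH$ is onto.

Suppose that an element of PBW degree $r\geqslant1$ lies in its kernel. Lift it to a polynomial $f\in\bfH$ of degree $r$ in elements of $\n$. Then $f$ is null. By Lemma~\ref{L:fun}(a), so is its restriction to each $\E(v_1)\times\dots\times\E(v_r)$. By \eqref{E:Rie} and \eqref{E:kun}, these restrictions are the components of the symmetrization of the symbol in $\bar\n^{\otimes r}$. So the symbol vanishes, which is a contradiction.\qed

\subsection{Proof of Theorem \ref{T:B}(a)}\label{S:a}

\subsubsection{Surjectivity}\label{S:surj}
Take a cycle in $\Lag(\frakM(v,w))$. The closure of its inverse image in $\R(v,w)$ is an invariant conical Lagrangian cycle. By (C1) it equals $\CC(h)$ for some $h\in\bfH(v,w)$.

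A decomposable point has a nonzero unframed direct summand. Apply Lemma~\ref{L:split} to $\tilde Q$, with $r=2$ and with this summand as the subrepresentation. By induction on $\dim\End$, we can write $h$ as the sum of an element of $\n(v,w)$ and of functions induced from nonzero unframed subrepresentations. The latter are killed by $C$. So $C$ is onto.

The same argument applies to families, by (C3) and because $\Ind$ commutes with specialization. Thus, for each Lagrangian family $\Lambda$ in $\frakM(v,w)$, there is a family $F$ such that
\begin{equation}\label{E:fam}
F_t\in\n(v,w)\ \text{for all }t,\qquad C(\psi_cF)=\Lambda_c\ \text{for all }c.
\end{equation}

\subsubsection{Injectivity}
Let $h\in\n(v,w)$ be nonzero, with $C(h)=0$. We use the notation of \S\ref{S:strata}, and abbreviate $\E=\E(v,w)$. Choose $\gamma$ minimal such that the support of $\CC(h)$ meets $S_\gamma$. Then $\gamma\neq0$, and the restriction of $\CC(h)$ to $U_\gamma$ is a nonzero cycle on $S_\gamma$.

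Let $\Lambda=G(v)\times_P\Lambda'$ be one of its components. Then $\Lambda'$ is a closed irreducible subset of $\calY$ of dimension $\dim\E-\dim\fraku$. It is stable under $\rho$, which contracts $\calY$ onto $Z_\gamma$. So its projection to $Z_\gamma$ is $\Lambda\cap Z_\gamma$. This set is isotropic in $\R^\rho=T^*\E^\rho$, hence it has dimension at most $\dim\E-n$. The fibers of $\calY$ have dimension $n-\dim\fraku$. So $\Lambda\cap Z_\gamma$ is Lagrangian in $\R^\rho$, and $\Lambda'$ is its full inverse image.

Thus $\CC(h)|_{U_\gamma}=\ind(c)$ for a nonzero Lagrangian cycle $c$ on $Z_\gamma$. By Lemma~\ref{L:strata}(b), the class $\iota^![\CC(h)]$ restricts to $\pm\varpi^nc$ over $Z_\gamma$. Lagrangian cycles are determined by their classes in the homology of an isotropic set. So Lemma~\ref{L:loc} gives
$$c=\pm\CC(h|_{\E^\rho})|_{Z_\gamma}.$$
But all points of $\E^\rho$ are decomposable, so $h|_{\E^\rho}=0$. This is a contradiction.\qed

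\subsection{Proof of Theorem \ref{T:B}(b)}

\subsubsection{}
Write $\frakM=\frakM(v,w)$ and $d_{v,w}=2d$. Every point of $\frakM_0(v,w)$ has a limit as $t\to0$ in $\Td$. By properness the same holds in $\frakM$. So $\frakM$ is the disjoint union of the attracting cells $X^+$ of the components $X$ of $\frakM^{\Td}$. We order them so that their successive unions are closed.

Along $X$, the symplectic form pairs the tangent weights $k$ and $1-k$. Hence $X^+\to X$ is an affine bundle of rank $d$, and exactly $\dim X$ of its weights are equal to $1$. By Lemma~\ref{L:chow} the homology of $X$ is even. So $H_*^{\Td}(\frakM)$ has a filtration with graded pieces $H_{*-2d}(X)[\hbar]$. The graded pieces of $H_{2d}^{\Td}(\frakM)$ are
\begin{equation}\label{E:piece}
H_{2d}^{\Td}(X^+)=\bigoplus_k\hbar^kH_{2k}(X).
\end{equation}
This proves that $H_{2d}^{\Td}(\frakM)\simeq\bar F_w(v)$, and that this space has dimension $\sum_X\dim H_*(X)$.

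\subsubsection{}
Let $\lambda$ be the contraction of $\omega$ with the vector field of $\Td$. A $\Td$-stable subvariety is isotropic if and only if $\lambda$ vanishes on it. Locally over $X$, choose homogeneous coordinates $(y,p,z)$ on $X^+$, of weights $0$, $1$ and at least $2$ respectively. The form $\lambda|_{X^+}$ has weight $1$ and vanishes on the vector field of $\Td$. Hence it is equal to $\sum_{k,l}a_{kl}(y)\,p_k\,dy_l$. The matrix $(a_{kl})$ is invertible, because $d\lambda=\omega$ pairs the weights $0$ and $1$.

So $\lambda$ defines an equivariant map $\kappa:X^+\to T^*X$ which pulls the Liouville form back to $\lambda|_{X^+}$. It is an affine bundle of rank $d-\dim X$.

Let $\Lambda\subset X^+$ be a closed irreducible $\Td$-stable subvariety which is Lagrangian in $\frakM$. The closure of $\kappa(\Lambda)$ is isotropic, so it has dimension at most $\dim X$. It follows that this closure is Lagrangian, and that $\Lambda$ is its inverse image. Conversely, the inverse image of a conical Lagrangian is Lagrangian. Thus $\kappa^*\circ\CC$ identifies $\Fun(X)$ with the space of $\Td$-stable Lagrangian cycles in $X^+$.

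\subsubsection{}
Let $\overline{\Lag}$ be the quotient of $\Lag(\frakM)$ by the cycles $\Lambda_0-\Lambda_\infty$, where $\Lambda$ runs over the Lagrangian families. The two fibers of a family have the same equivariant class. So we have a map
\begin{equation}\label{E:class}
\overline{\Lag}\to H_{2d}^{\Td}(\frakM).
\end{equation}

This map is onto. Indeed, let $Y\subset X$ be a subvariety of dimension $k$. In \eqref{E:piece}, the class of the inverse image of the conormal variety of $Y$ is $\hbar^k[Y]$ plus terms with lower powers of $\hbar$. These classes span \eqref{E:piece}, by Lemma~\ref{L:chow}.

Now filter $\overline{\Lag}$ by the closed unions of cells. By (C3), a family of functions on $X$ gives a Lagrangian family in $X^+$, and we can take its closure in $\frakM\times\bbP^1$. So the graded piece attached to $X$ is a quotient of $\Fun(X)$ modulo null functions. By Lemmas \ref{L:fun}(b) and \ref{L:chow} we get
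$$\dim\overline{\Lag}\leqslant\sum_X\dim H_*(X).$$
Hence \eqref{E:class} is bijective.

By part (a), the map $\cc$ sends $\n(v,w)$ onto $H_{2d}^{\Td}(\frakM)$. By (C3) it kills the null functions. Conversely, let $h\in\n(v,w)$ with $\cc(h)=0$. Then $C(h)=\Lambda_0-\Lambda_\infty$ for a Lagrangian family $\Lambda$. Choose $F$ as in \eqref{E:fam}. By \eqref{E:psin} and part (a), we have $h=\psi_0F-\psi_\infty F$.\qed

\subsection{Proof of Theorem \ref{T:B}(c)}\label{S:c}

Put $h=h_2*h_1$. A point in the support of $\CC(h)$ preserves a subspace $V_1\oplus W_1$. So its image in $\frakM_0(v,w)$ has a limit as $t\to0$ in $A$. Hence $C(h)$ is supported on $\mathfrak L_+$.

Let $X'=\frakM(v_1',w_1)\times\frakM(v_2',w_2)$, with the associated group $\tilde A$ and spaces $N$, $N'$. We have $\E(v,w)^{\tilde A}=\E(v_1',w_1)\times\E(v_2',w_2)$. Let $h'$ be the restriction of $h$ to this space. By \eqref{E:Rie}, we have $h'=h_1\boxtimes h_2$ if $v_1'=v_1$, and $h'=0$ otherwise.

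Apply Lemma~\ref{L:loc} to the group $G(v_1')\times G(v_2')\times A_w\times S$, which contains $\tilde A$ as a direct factor, and restrict to the stable locus. There the moment map is a submersion. So $\iota^!$ is the restriction to $X'$ followed by the product by the excess class $\eu(N'\otimes\hbar)$. We obtain
$$\eu(N'\otimes\hbar)\cap\cc(h)|_{X'}=\eu_{\tilde A}(N)\,\cc(h')+\text{terms of degree less than $\dim N$ in }\varpi.$$
The leading term of $\eu(N'\otimes\hbar)$ is $\eu_{\tilde A}(N')$. Hence $\cc(h)$ satisfies \eqref{E:stab} for $y=\cc(h_1)\otimes\cc(h_2)$. This proves the first formula.

The function $h_1*h_2$ has the same restrictions $h'$, and its cycle is supported on $\mathfrak L_-$. This proves the second formula.\qed

\section{The quantum group}

\subsection{Definition of $\calB$}\label{S:B}

\subsubsection{}
Let $q$ be the basic character of $\Td$. For a vector bundle or a representation $U$, put $\Lambda_{-1}U=\sum_k(-1)^k\Lambda^kU$. By \cite[\S2.4]{VV}, the pushforward to $\R(v)$ gives an embedding
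\begin{equation}\label{E:emb}
\calA(v):=K^{G(v)\times T}(\M(v))\otimes\bbF\ \subset\ \bbF[z_{i,k}^{\pm1}\,;\,i\in I,\ 1\leqslant k\leqslant v_i].
\end{equation}
This holds for any quiver, and for any torus which contains the two subgroups rescaling $x$ and $x^*$. The image consists of the symmetric Laurent polynomials which satisfy the wheel conditions \cite{N1}.

Put $\hat m=m/\Lambda_{-1}\E(v)^*$. Let $m_1\in\calA(v_1)$ be attached to the subrepresentation and $m_2\in\calA(v_2)$ to the quotient. The product in the K-theoretic Hall algebra $\calA$ is given by
\begin{equation}\label{E:shuffle}
\widehat{m_2*m_1}=\Sym\Big(\hat m_1\,\hat m_2\prod_\chi\frac{1-q\chi}{1-\chi}\Big).
\end{equation}
Here $\Sym$ is the sum over the shuffles, and $\chi$ runs over the weights of the dual of
$$\Hom_I(V_1,V_2)\oplus\bigoplus_{i\to j}\Hom(V_{2,i},V_{1,j}).$$
This is the product of \cite{N1}, \cite{N2}, up to the order of the factors and a twist by characters of $T$.

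\subsubsection{}
The slope zero subalgebra $\calB\subset\calA$ consists of the elements $m$ such that $\hat m$ has a finite limit whenever a set of variables is multiplied by $t$, and $t$ tends to $0$ or to $\infty$. In particular $m$ is homogeneous of degree zero. By \cite{N2}, sending $\gamma$ of the variables to infinity gives maps
$$\Delta_\gamma:\calB(v)\to\calB(\gamma)\otimes\calB(v-\gamma),$$
which are the components of a coassociative coproduct. In such a limit, each fraction in \eqref{E:shuffle} is either unchanged or tends to $1$ or $q$. So $\Delta$ is multiplicative up to powers of $q$.

\subsection{Motivic Chern classes}

Let $Y$ be a smooth variety with a projective $G(v)\times\Ts$-equivariant map $p$ to $\E(v)$. Such varieties span the motivic Hall algebra. The motivic Chern class is
$$\mC(Y)=p_*\Lambda_{-1}(q\,T^*Y)\in K^{G(v)\times T}(\E(v)),$$
see \cite{FRW}. Let $\calK(v)$ be the $\bbF$-span of these classes. Theorem C says that $\mC$ is multiplicative and that $\calK=\calB$.

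The class $\mC(Y)$ is the pushforward of the Koszul complex of the section which defines $Z_p$ in \S\ref{S:res}. Since $Z_p$ maps to $\M(v)$, we have $\mC(Y)\in\calA(v)$.

The Hall product of $Y_2$ and $Y_1$ is $G(v)\times_PY'$, where $Y'$ is the vector bundle of extensions over $Y_1\times Y_2$. Localization on $G(v)/P$ shows that its motivic Chern class is given by \eqref{E:shuffle}, compare \cite{Rim}. So $\mC$ is multiplicative.

Let $\rho$ be a cocharacter of $G(v)$, and write $\E(v)=\E(v)^\rho\oplus N$. Let $Y_k$ be the components of $Y^\rho$, with normal bundles $N_k$. Localization gives
\begin{equation}\label{E:lim}
\frac{\mC(Y)}{\Lambda_{-1}N^*}=\sum_kp_*\Big(\Lambda_{-1}(q\,T^*Y_k)\,\frac{\Lambda_{-1}(qN_k^*)}{\Lambda_{-1}N_k^*}\Big)\ \longrightarrow\ \sum_kq^{n_k}\mC(Y_k)
\end{equation}
in either limit along $\rho$, for some integers $n_k$, as in \cite{FRW}. Hence $\calK$ is a subalgebra of $\calB$.

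\subsection{Proof of Theorem C}

\subsubsection{}
Fix a vertex $i$, and let $\tilde Q$ be the quiver attached to $w=\delta_i$. Let $u$ be the variable at the vertex $\infty$. It absorbs the equivariant parameter of the new arrow. Let $\tilde\calB(v)$ and $\tilde\calK(v)$ be the spaces for $\tilde Q$ in dimension $v+\delta_\infty$, and let $e=1\in\tilde\calK(0)$. Restriction to the stable locus gives a map
$$\operatorname{res}:\tilde\calB(v)\to K^T(\frakM(v,\delta_i))\otimes\bbF.$$

\begin{lemma}\label{L:window}\hfill
\begin{enumerate}
\item The restriction of $\operatorname{res}$ to $\tilde\calK(v)$ is onto.
\item The kernel of $\operatorname{res}$ is $J(v)=\sum_{\gamma\neq0}\tilde\calB(v-\gamma)*\calB(\gamma)$.
\end{enumerate}
\end{lemma}

\begin{proof}
By localization and Lemma~\ref{L:chow}, the dimension of the target is the rank of $F_i(v)$. By \eqref{E:vir}, the Chern character of $\operatorname{res}\mC(Y)$ is $\pm\cc(p_*1_Y)$ plus terms of higher cohomological degree. By \eqref{E:span} and \S\ref{S:res}, we can choose varieties $Y$ whose classes $\cc(p_*1_Y)$ form a basis of $F_i(v)$ over the fraction field of $\Bbbk$. The corresponding classes in K-theory are linearly independent, because the lowest degree term of a relation would be a relation in homology. This proves (a).

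We turn to (b). The classes in $J(v)$ are supported on the unstable locus, so they lie in the kernel. Let $\calW(v)\subset\tilde\calB(v)$ be the common kernel of the maps
$$\Delta_\gamma:\tilde\calB(v)\to\calB(\gamma)\otimes\tilde\calB(v-\gamma),\qquad0\neq\gamma\in\bbN^I.$$
It is enough to prove that $\tilde\calB(v)=\calW(v)+J(v)$, and that $\operatorname{res}$ is injective on $\calW(v)$.

Let $m\in\tilde\calB(v)$ lie outside $\calW(v)$. Choose $\gamma$ maximal with $\Delta_\gamma m\neq0$, and write $\Delta_\gamma m=\sum_kb_k\otimes m_k$ with linearly independent $b_k$. By coassociativity we have $m_k\in\calW(v-\gamma)$. Hence $\Delta_{\gamma'}(m_k*b_k)$ vanishes unless $\gamma'\leqslant\gamma$. For $\gamma'=\gamma$ it equals $b_k\otimes m_k$ times a power of $q$ which is independent of $k$. So we can kill $\Delta_\gamma m$ by subtracting an element of $J(v)$, changing only the components with $\gamma'\leqslant\gamma$. By induction we get $m\in\calW(v)+J(v)$.

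Now let $m\in\calW(v)$ with $\operatorname{res}(m)=0$. We add the strata $S_\gamma$ of \S\ref{S:strata} to $S_0$ one at a time, in increasing order, and we show that $m$ vanishes on each of the resulting open sets. Assume that $m$ vanishes before $S_\gamma$ is added. Then, on the next open set, $m$ is the pushforward of a class on $S_\gamma$. By Lemma~\ref{L:strata}(a), this class is $\ind(c)$ for some class $c$ on $Z_\gamma$.

Suppose that $c\neq0$. The extreme $\rho$-weights of the Euler class in Lemma~\ref{L:strata}(b) differ by $n$, and their coefficients are invertible. So $\iota^!m$ contains two $\rho$-weights which differ by at least $n$. On the other hand, $\iota^!m$ is a class on $\M(\gamma)\times\M(v-\gamma,\delta_i)$. The embedding \eqref{E:emb} for the quiver $Q\sqcup\tilde Q$ sends it to the Laurent polynomial $m$. Since $m\in\tilde\calB(v)$, its $\rho$-weights lie in the interval spanned by those of $\Lambda_{-1}\E(v,\delta_i)^*$, which has length $n$. Since $\Delta_\gamma m=0$, one end of this interval does not occur. This is a contradiction. So $c=0$, and by induction $m=0$.
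\end{proof}

\subsubsection{}
We prove that $\calK(v)=\calB(v)$ by induction on $v$. Let $v\neq0$, and choose $i$ with $v_i\neq0$. By Lemma~\ref{L:window} we have $\tilde\calB(\gamma)=\tilde\calK(\gamma)+J(\gamma)$ for all $\gamma$. With the induction hypothesis this gives successively $\tilde\calB(\gamma)=\tilde\calK(\gamma)$ for all $\gamma<v$, and then
$$\tilde\calB(v)=\tilde\calK(v)+e*\calB(v).$$

Let $b\in\calB(v)$. Choose $b'\in\calB(v)$ such that $m=b*e-e*b'$ belongs to $\tilde\calK(v)$. By \eqref{E:shuffle} we have
$$\hat m=\hat b-\hat b'\prod_{k=1}^{v_i}\frac{1-qu/z_{i,k}}{1-u/z_{i,k}}.$$
Apply \eqref{E:lim} to the cocharacter which rescales the vertex $\infty$. Its fixed locus is $\E(v)$. The limits $u\to0$ and $u\to\infty$ show that $b-b'$ and $b-q^{v_i}b'$ both belong to $\calK(v)$. Hence $b\in\calK(v)$. Theorem C is proved.\qed

\end{document}
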